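# Uniqueness of the Minimum-Cost Perfect Matching of a Randomly Weighted Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random dimer model at zero temperature: the edges of $\mathbb Z^d$ carry independent random weights, and one seeks a perfect matching of least cost per unit volume. For every $d\ge2$ and every log-concave weight density, we prove that the optimal translation-invariant matching is almost surely unique and is a deterministic function of the weights. It follows that the optimal matching of a large torus converges locally, that nearly optimal matchings share almost all of its edges, and that its cost obeys a central limit theorem. We also show that the ground state energy is a strictly convex function of the mean current. The main tool is a reverse Poincaré inequality for the difference of two concave functions.

## I. Introduction

The ground states of several disordered systems are minimum-cost perfect matchings of a lattice with random edge weights. Examples include the random dimer model [1] and elastic surfaces on a random substrate [2]. On a finite graph, continuous weights make the optimum unique. This says little about large systems, where two very different matchings might have the same cost to leading order. The optimum near a given site could then depend on arbitrarily distant weights.

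In this work, we show that this does not happen on $\mathbb Z^d$ for any $d\ge 2$. Krishnan and Ray [3] proved uniqueness of the infinite-volume limit when vertices may be left unmatched. Their argument relies on unmatched vertices and does not cover perfect matchings.

We treat the problem as an infinite linear program. Optimal vertex prices confine every optimal solution to a forest, and leaf removal determines the solution except along certain bi-infinite paths. Most of the work lies in excluding these paths.

Our contributions are the following.

- *Unique Optimal Matching:* There is exactly one optimal invariant solution, even among fractional and randomized ones. It is a perfect matching determined by the weights (Theorem 10). Gaussian, exponential and uniform weights are all covered.
- *An Inequality for Pairs of Concave Functions:* If the gradient of $f_++f_-$ is stable under noise, then the variance of $f_+-f_-$ controls its gradient (Proposition 7). This result does not involve matchings.
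- *Convergence, Stability and Gaussian Fluctuations:* The optimal matching of the torus converges locally, is essentially unique, and is stable under small changes of the weights. Its cost is asymptotically normal (Theorems 11 and 12).
- *Strictly Convex Surface Tension:* The optimal cost is strictly convex in the mean current, and each interior current has a unique minimizer (Theorem 13).

Section II describes the model. Section III reduces uniqueness to the absence of certain bi-infinite paths, and Section IV excludes them. Section V derives the consequences. We review related work in Section VI and conclude in Section VII.

## II. Problem Formulation

### A. Invariant matching problem

Let $\mathcal E$ be the set of nearest-neighbor edges of $\mathbb Z^d$, and let $\mathbf e_1,\dots,\mathbf e_d$ be the unit vectors. A vertex is *even* if its coordinates have even sum. Let $\Gamma$ be the group of translations by even vectors. Every edge is a $\Gamma$-translate of exactly one of the $2d$ edges at the origin.

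A *fractional matching* is a vector $y\in[0,1]^{\mathcal E}$ with $\sum_{e\ni v}y_e=1$ at every vertex $v$. Perfect matchings are the integral ones. The constant vector $\nu\equiv 1/(2d)$ is another example.

Let $w=(w_e)$ be the random weights. A random field on $\mathcal E$ is *invariant* if its joint law with $w$ is $\Gamma$-invariant. It may use randomness beyond $w$. It is a *factor* if it is a measurable $\Gamma$-equivariant function of $w$. For jointly invariant fields we write
$$\langle y,z\rangle=\mathbb E\sum_{e\ni 0}y_ez_e .$$
The invariant matching problem is
$$\textbf{IMP}:\quad \min\ \langle w,y\rangle\quad\text{over invariant fractional matchings } y .$$
We denote its value by $c_*$.

*Example 1:* Take $d=1$ and i.i.d. continuous integrable weights. The graph has no cycles and no ties. Yet its two perfect matchings have the same cost per site, so both are optimal. Continuity of the weights is therefore not enough for uniqueness.

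### B. Model assumptions

*Assumption 1 (Dimension):* $d\ge2$.

*Assumption 2 (Weights):* $w_e=X_e+h_e$, where the $X_e$ are i.i.d. with a log-concave density $\rho$, and $h$ is deterministic and $\Gamma$-invariant.

The main case is $h=0$. General $h$ is needed for Theorem 13. A log-concave density is bounded and unimodal, has all moments, and is positive and continuous in the interior of its support.

### C. Finite approximations

For even $n\ge4$, let $\mathbb T_n$ be the torus with vertex set $[-n/2,n/2)^d\cap\mathbb Z^d$. Its edge $\{v,v+\mathbf e_i\}$ receives the weight of the corresponding lattice edge. For $\lambda\in(0,1]$ and supplies $\beta=(\beta_v)$, consider
$$\textbf{P}(n,\lambda,\beta):\quad \min_{x\ge0}\ w\cdot x+\frac\lambda2|x|^2\quad\text{subject to}\quad \sum_{e\ni v}x_e=\beta_v,\ \ v\in\mathbb T_n .$$
When the problem is feasible, its minimizer is the Euclidean projection of $-w/\lambda$ onto the feasible set. The optimal value is thus a concave function of $w$ whose gradient is the minimizer, and this gradient is Lipschitz.

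We extend fields on $\mathbb T_n$ periodically. Weak limits are always taken jointly with $w$, in the product topology. If fields on $\mathbb T_n$ are jointly invariant with the torus weights under even shifts, their weak limits as $n\to\infty$ are invariant.

Since the law of $w$ is fixed, any measurable function of $w$ may be adjoined to a weakly convergent sequence. (Approximate it in probability by continuous functions.) In particular, if the limit equals a function of $w$ on an event determined by $w$, then the convergence holds in probability on that event.

## III. Structure of the Optimal Set

### A. Optimal prices

*Definition 1 (Exact and balanced fields):* A field $g$ is *exact* if $g_{\{v,v'\}}=u(v)+u(v')$ for some function $u$ on the vertices, called its *price function*. On $\mathbb Z^d$ we normalize $u(0)=0$. An integrable invariant field is *balanced* if $\mathbb Eg_{\{0,\mathbf e_i\}}=\mathbb Eg_{\{0,-\mathbf e_i\}}$ for all $i$.

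On $\mathbb Z^d$, exactness means that the alternating sum around each unit square vanishes. It is therefore preserved by limits and conditional expectations.

**Lemma 1.** *Let $g$ be an integrable, exact, balanced factor with price function $u$. Then $\mathbb E|u(v)|=o(|v|)$ as $|v|\to\infty$, and $\langle g,y\rangle=\langle g,\nu\rangle$ for every invariant fractional matching $y$.*

**Lemma 2.** *Let $n_k\to\infty$ and $\lambda_k\to\lambda\in[0,1]$. Suppose that the minimizers of $\mathbf P(n_k,\lambda_k,1)$ converge weakly to $x$. Then there is an integrable factor $\bar r\ge0$ such that $w+\lambda\mathbb E[x\mid w]-\bar r$ is exact and balanced, and*
$$\langle w+\lambda\mathbb E[x\mid w],\,y\rangle=\langle w+\lambda x,\,x\rangle+\langle\bar r,y\rangle\tag{1}$$
*for every invariant fractional matching $y$.*

Both proofs are in Appendix A. With $\lambda=0$, equation (1) shows that every such limit $x$ is optimal. We fix one resulting factor $\bar r$ and let $u$ be the price function of $w-\bar r$. Then
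$$\langle w,y\rangle=c_*+\langle\bar r,y\rangle .\tag{2}$$
Hence $y$ is optimal if and only if it is almost surely supported on the *tight graph* $F=\{e:\bar r_e=0\}$.

### B. The tight graph

**Lemma 3.** *If $r$ is an invariant field and $w-r$ is exact, then almost surely $\{e:r_e=0\}$ is a forest whose components have at most two ends.*

*Proof:* Every cycle has even length. If $r$ vanishes on a cycle, the alternating sum of $w$ around it is zero. This has probability zero for each of the countably many cycles.

The bound on ends is the Burton–Keane argument [4]. In a forest, the number of vertices of a box that have three infinite branches is at most the number of edges leaving the box. By invariance, each vertex has this property with probability zero. ∎

We now remove leaves, as is done for finite allocation problems in [5]. Let $y$ be a fractional matching supported on $F$. One exists almost surely, since IMP has an optimal solution.

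Suppose that deleting $e\in F$ leaves a finite piece of its component. Add the constraints of the even vertices of that piece and subtract those of its odd vertices. This expresses $y_e$ as an integer determined by $F$, so $y_e\in\{0,1\}$.

The remaining edges of $F$ form disjoint bi-infinite paths, one in each two-ended component. At each vertex of such a path, the two path edges have a determined sum, either $0$ or $1$. If the sum is $0$ at some vertex, all values on the path are determined and integral.

*Definition 2 (Free line):* A *free line* is one of these paths on which the sum is $1$ at every vertex. Let $\bar x$ equal $1/2$ on the free lines and equal the determined values elsewhere.

On a free line, $y$ alternates between $t$ and $1-t$ for some $t\in[0,1]$. Since $t^2+(1-t)^2$ is uniquely minimized at $t=1/2$, we have proved the following.

**Lemma 4.** *The field $\bar x$ is an optimal solution of IMP and a factor. Every optimal $y$ agrees with $\bar x$ off the free lines. If also $\langle y,y\rangle\le\langle\bar x,\bar x\rangle$, then $y=\bar x$ almost surely.*

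The quadratic term in $\mathbf P$ selects this solution.

**Lemma 5.** *There are $n_k\to\infty$ and $\lambda_k\to0$ such that the minimizers $x_k$ of $\mathbf P(n_k,\lambda_k,1)$ satisfy $x_{k,e}\to\bar x_e$ in probability for every edge $e$.*

*Proof:* Fix $\lambda>0$ and let $x^\lambda$ be a weak limit point of the minimizers as $n\to\infty$. Equation (1) with $y=\bar x$ gives
$$0\le\langle w,x^\lambda\rangle-c_*\le\lambda\big(\langle x^\lambda,\bar x\rangle-\langle x^\lambda,x^\lambda\rangle\big).$$
So $\langle w,x^\lambda\rangle\le c_*+\lambda$, and $\langle x^\lambda,x^\lambda\rangle\le\langle\bar x,\bar x\rangle$ by Cauchy–Schwarz. By Lemma 4, every weak limit point of $x^\lambda$ as $\lambda\to0$ equals $\bar x$. A diagonal argument completes the proof. ∎

## IV. Analysis of the Free Lines

We show in two steps that free lines do not exist. Throughout this section, $n_k$, $\lambda_k$ and $x_k$ are those of Lemma 5. We identify a finite path $\sigma$ with the vector that equals $+1,-1,+1,\dots$ on its successive edges and $0$ elsewhere.

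### A. The case of several lines

**Proposition 6.** *Almost surely there is at most one free line.*

The proof is in Appendix B, and we outline it here. Perturb the weights by noise of size $\kappa$. The old solution remains optimal up to $O(\kappa^2)$ per site, so along a free line the change in prices must track the accumulated noise.

If there are two lines, we can link distinct lines at nearby points, with any small density $p$ of links. This creates many cycles. The noise around them is not a price difference, and it forces an error of order $\kappa\sqrt p$ per site. Taking $p$ to be a large multiple of $\kappa^2$ gives a contradiction.

### B. An inequality for two concave functions

The preceding argument fails for a single line, whose distant parts may seldom come close to each other. For that case we need a different tool.

**Proposition 7.** *Let $X_1,\dots,X_N$ be i.i.d. with log-concave density $\rho$. Let $Y_t=tX+B_t$, where $B$ is an independent standard Brownian motion in $\mathbb R^N$, and let $\mathbb E_t$ denote conditional expectation given $Y_t$. Let $f_+$ and $f_-$ be concave functions on $\mathbb R^N$ with Lipschitz gradients taking values in $[0,2]^N$. Put $G=f_+-f_-$ and $U=\nabla(f_++f_-)$, both evaluated at $X$. Then for all $T\ge1$,*
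$$\mathbb E|\nabla G|^2\le C\Big(T\operatorname{Var}G+\mathbb E|U-\mathbb E_TU|^2+NT^{-1/3}\Big),\tag{3}$$
*where $C$ depends only on $\rho$.*

The proof is in Appendix C. The sensitivity of a gradient to noise is measured by the Hilbert–Schmidt norms of averaged Hessians. For two negative semidefinite matrices, the norm of the difference is at most the norm of the sum. So $\nabla G$ is at least as stable as $U$, up to a small error, and a large stable gradient forces a large variance.

### C. The case of a single line

Suppose that almost surely there is exactly one free line $\gamma$. Fix an even vertex $a$ and an odd vertex $b$, and set
$$\varepsilon=\frac1{4d},\qquad \beta^\pm=1\pm\varepsilon(\mathbf 1_a+\mathbf 1_b).$$
The problems $\mathbf P(n_k,\lambda_k,\beta^\pm)$ are feasible: add to $\nu$ the vector of any path from $a$ to $b$, multiplied by $\pm\varepsilon$. Let $f_k^\pm$ be their values and $x_k^\pm$ their minimizers, and put $G_k=f_k^+-f_k^-$.

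Let $A$ be the event that $a$ and $b$ both lie on $\gamma$. On $A$, let $\sigma$ be the subpath of $\gamma$ from $a$ to $b$.

**Lemma 8.** *On $A$, the following limits hold in probability as $k\to\infty$:*
$$x^\pm_{k,e}\to\bar x_e\pm\varepsilon\sigma_e\ \text{ for every } e,\qquad G_k\to2\varepsilon\,(u(a)+u(b)).$$

The proof is in Appendix C. Thus $x_k^++x_k^-$ is close to the factor $2\bar x$, which is stable under noise. The difference $x_k^+-x_k^-$ is carried by a path that can fill a positive fraction of a box. We will see that $G_k$ is then too small for (3) to hold.

**Proposition 9.** *Almost surely there is no free line.*

*Proof:* By ergodicity, a free line exists with probability $0$ or $1$. Suppose the latter. By Proposition 6, we are in the setting above. Constants $c,C>0$ below do not depend on the parameters $\ell$, $\delta$ and $T$.

*Step 1: Choice of $a$ and $b$.* Let $\Lambda$ be the set of edges whose even endpoint is in $[-\ell,\ell]^d$, with $\ell$ large. The number $m$ of edges of $\gamma$ in $\Lambda$ has mean at least $c|\Lambda|$.

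Order these edges along $\gamma$ and let $j=\lfloor m/3\rfloor$. The first $j$ edges have at least $j/2$ even endpoints, and the last $j$ have at least $j/2$ odd endpoints. Any two such vertices are joined by a subpath of $\gamma$ with at least $j$ edges in $\Lambda$. By Jensen's inequality,
$$\sum_{a,b}\mathbb E\big[\mathbf 1_A\,|\sigma\cap\Lambda|\big]\ge\tfrac14\mathbb Ej^3\ge c|\Lambda|^3,$$
where the sum is over the $O(|\Lambda|^2)$ pairs of an even and an odd endpoint of $\Lambda$. We fix a pair for which
$$\mathbb E\big[\mathbf 1_A\,|\sigma\cap\Lambda|\big]\ge c|\Lambda|.\tag{4}$$

*Step 2: Conditioning.* Let $\delta>0$ be small. Approximate the events $\{a\in\gamma\}$ and $\{b\in\gamma\}$ by translates of two fixed cylinder events. This gives an event $H$ with $\mathbb P(H\triangle A)\le\delta$ that depends on at most $C_\delta$ weights, with $C_\delta$ independent of $\ell$. Let $\Lambda'$ be $\Lambda$ with those edges removed. Let $\mathcal G$ be generated by the weights outside $\Lambda'$, so that $H\in\mathcal G$.

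Attach an observation $Y_{T,e}$ as in Proposition 7 to every edge. Let $\mathcal G_T$ be generated by $\mathcal G$ and the observations in $\Lambda'$. Given $\mathcal G$, apply Proposition 7 to $f_k^\pm$ as functions of $(X_e)_{e\in\Lambda'}$. Multiplying by $\mathbf 1_H$ and taking expectations gives
$$\begin{aligned}\mathbb E\Big[\mathbf 1_H\sum_{e\in\Lambda'}(x^+_{k,e}-x^-_{k,e})^2\Big]\le{}& CT\,\mathbb E\big[\mathbf 1_H\operatorname{Var}(G_k\mid\mathcal G)\big]+C|\Lambda|T^{-1/3}\\&+C\,\mathbb E\Big[\mathbf 1_H\sum_{e\in\Lambda'}\operatorname{Var}(x^+_{k,e}+x^-_{k,e}\mid\mathcal G_T)\Big].\end{aligned}\tag{5}$$
We let $k\to\infty$, with $\ell$ large in terms of $\delta$.

*Step 3: The left side.* By Lemma 8 and (4), its lower limit is at least
$$4\varepsilon^2\big(c|\Lambda|-\delta|\Lambda|-C_\delta\big),$$
which is at least $2\varepsilon^2c|\Lambda|$ for small $\delta$ and large $\ell$.

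*Step 4: The last term.* Define
$$\alpha(T)=\max_{e\ni0}\mathbb E\operatorname{Var}\big(\bar x_e\mid (Y_{T,e'})_{e'\in\mathcal E}\big).$$
Conditioning on $Y_T$ is equivalent to conditioning on $(Y_t)_{t\le T}$, and $Y_t/t\to X$. Since $\bar x$ is a function of $X$, martingale convergence gives $\alpha(T)\to0$ as $T\to\infty$. Knowing the weights outside $\Lambda'$ exactly only helps, so $\mathbb E\operatorname{Var}(\bar x_e\mid\mathcal G_T)\le\alpha(T)$.

Use $2\mathbb E[\bar x_e\mid\mathcal G_T]$ as a predictor of $x^+_{k,e}+x^-_{k,e}$. This sum converges to $2\bar x_e$ on $A$, and it always lies in $[0,4]$. Hence the upper limit of the last term in (5) is at most $C(\alpha(T)+\delta)|\Lambda|$.

*Step 5: The variance term.* By invariance and Lemma 1,
$$\mathbb E|u(a)+u(b)|=\mathbb E|u(b-a)|=o(\ell).$$
This is $o(|\Lambda|^{1/2})$ because $d\ge2$. For large $\ell$, Lemma 8 therefore gives
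$$\limsup_k\mathbb P\big(H,\ G_k^2>\delta|\Lambda|\big)\le2\delta .$$

Let $\tilde G_k$ be obtained from $G_k$ by resampling the weights in $\Lambda'$. It satisfies the same bound. The function $G_k$ is $2$-Lipschitz in each weight, so its Doob martingale differences are bounded by $2(|X_e|+\mathbb E|X_e|)$. Burkholder's inequality gives $\mathbb E(G_k-\tilde G_k)^4\le C|\Lambda|^2$.

We have $(G_k-\tilde G_k)^2\le4\delta|\Lambda|$ on $H$, except on an event whose probability has upper limit at most $4\delta$. By Cauchy–Schwarz,
$$\limsup_k\mathbb E\big[\mathbf 1_H\operatorname{Var}(G_k\mid\mathcal G)\big]=\tfrac12\limsup_k\mathbb E\big[\mathbf 1_H(G_k-\tilde G_k)^2\big]\le C\sqrt\delta\,|\Lambda| .$$

Inserting Steps 3–5 into (5) yields
$$c\le C\big(T\sqrt\delta+\alpha(T)+T^{-1/3}\big).$$
This is false when $T$ is large and $\delta$ is small in terms of $T$. ∎

Lemma 4 and Proposition 9 give our main result.

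**Theorem 10.** *Under Assumptions 1 and 2, there is a perfect matching $M$ of $\mathbb Z^d$ that is a factor of $w$ and solves IMP. Every optimal solution of IMP equals $M$ almost surely.*

When $h=0$, uniqueness also makes $M$ equivariant under all automorphisms of the lattice.

## V. Consequences of Uniqueness

### A. The optimal matching of a large torus

Let $M_n$ be the minimum-weight perfect matching of $\mathbb T_n$, and let $L_n$ be its weight. All limits are along even $n$.

**Theorem 11.** *Under Assumptions 1 and 2, the following hold.*

1. *(Local convergence) For every edge $e$, $\mathbb P(M_{n,e}\ne M_e)\to0$.*
2. *(Essential uniqueness) For every $\eta>0$ there is $\delta>0$ with the following property. For all large $n$, with probability at least $1-\eta$, every perfect matching of $\mathbb T_n$ of weight at most $L_n+\delta n^d$ differs from $M_n$ in at most $\eta n^d$ edges.*
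3. *(Stability) For every $\eta>0$ there is $\delta>0$ with the following property. Let $(X_e,X'_e)$ be i.i.d. pairs with both marginals $\rho$ and $\mathbb P(|X_e-X_e'|>\delta)\le\delta$. Let $M_n'$ be optimal for $X'+h$. Then $\limsup_n n^{-d}\,\mathbb E|M_n\triangle M_n'|\le\eta$.*

*Proof:* The torus is bipartite, so $M_n$ is also optimal among fractional matchings. In particular, its weight is at most that of the minimizer of $\mathbf P(n,1/n,1)$. By Lemma 2, all weak limit points of these minimizers have cost $c_*$. Hence $\limsup\langle w,M_n\rangle\le c_*$.

Now let $y_n$ be any perfect matchings of $\mathbb T_n$, jointly invariant with the weights under even shifts, such that $\limsup\langle w,y_n\rangle\le c_*$. Their weak limit points solve IMP. By Theorem 10, $y_n\to M$ in probability on each edge. This proves part 1.

Suppose part 2 fails. Then along some sequence $n\to\infty$, $\delta\to0$, a violating matching exists with probability at least $\eta$. Let $y_n$ be uniform among the violating matchings when there is one, and let $y_n=M_n$ otherwise. Both $y_n$ and $M_n$ converge to $M$. By invariance, $\mathbb E|y_n\triangle M_n|=o(n^d)$, which is a contradiction.

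For part 3, invariance and part 1 give
$$n^{-d}\,\mathbb E|M_n\triangle M_n'|\to\tfrac12\sum_{e\ni0}\mathbb E|M_e(X+h)-M_e(X'+h)|.$$
Approximate $M_e$ in $L^1$ by a bounded Lipschitz function of finitely many weights. This shows that the right side tends to $0$ with $\delta$, uniformly over the couplings. ∎

**Theorem 12.** *There is $\varsigma\in(0,\infty)$ such that $n^{-d}\operatorname{Var}L_n\to\varsigma^2$ and*
$$n^{-d/2}(L_n-\mathbb EL_n)\Rightarrow\mathcal N(0,\varsigma^2).$$

The proof is in Appendix D. By local convergence, the martingale increments of $L_n$ can be replaced by functions of finitely many weights.

### B. Strict convexity of the surface tension

The *mean current* of an invariant fractional matching $y$ is the vector with coordinates
$$J_i(y)=\mathbb E\big[y_{\{0,\mathbf e_i\}}-y_{\{0,-\mathbf e_i\}}\big].$$
For $d=2$ it is, up to rotation and scaling, the slope of the height function. For $\|s\|_1\le1$, define the zero-temperature surface tension
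$$S(s)=\min\{\langle X,y\rangle:\ J(y)=s\}.$$
Deterministic $\Gamma$-invariant fields realize every such $s$, and the minimum is attained by weak compactness. Averaging solutions shows that $S$ is convex.

**Theorem 13.** *For each $s$ with $\|s\|_1<1$, the minimizer defining $S(s)$ is almost surely unique. It is a perfect matching and a factor of $X$. The function $S$ is strictly convex on $\{\|s\|_1<1\}$.*

*Proof:* Let $\xi$ be a subgradient of $S$ at $s$, and define $h$ by $h_{\{0,\pm\mathbf e_i\}}=\mp\xi_i$. Then
$$\langle X+h,y\rangle=\langle X,y\rangle-\xi\cdot J(y).$$
Every minimizer for $S(s)$ therefore solves IMP with weights $X+h$, and Theorem 10 applies.

If $S$ were affine on a segment with midpoint $s$, then $\xi$ would be a subgradient at every point of the segment. The same IMP would then have solutions with different currents, contradicting Theorem 10. ∎

## VI. Related Work

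The closest work is that of Krishnan and Ray [3]. They prove local convergence, stability and a central limit theorem for the monomer-dimer model on $\mathbb Z^d$, where a vertex may stay unmatched at a cost. They exclude bi-infinite disagreement paths by a local change of weights that favors an unmatched vertex. No such change is available for perfect matchings. Later uniqueness results for monomer-dimer ground states concern Galton–Watson trees [6] and bipartite graphs [7]. The perfect matching model on lattices has been studied numerically in [1], [2].

In the mean-field setting, Aldous [8] introduced asymptotic essential uniqueness and proved it for the random assignment problem. Mordant [9] proved a central limit theorem for that problem. Theorems 11 and 12 are lattice counterparts of these results.

Our division into two cases has a parallel in the work of Newman and Stein [10], who reduce the disagreement between two planar spin glass ground states to a single domain wall of positive density. The comparison of volume-order variance with a boundary-order bound goes back to Aizenman and Wehr [11]. Here the boundary consists of two points, which is why the comparison works in every dimension $d\ge2$. For strict convexity of the surface tension of random surfaces without disorder, see Sheffield [12].

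Several of our techniques come from elsewhere. Gajić, Huang and Rimoldi [5] prove uniqueness for a finite allocation problem by showing that generic coefficients make the support acyclic and then removing leaves. Section III-B uses that argument. Half-integral solutions on disjoint lines also appear in the work of Bowen, Kun and Sabok [13] on measurable matchings.

The link between small variance and noise sensitivity is developed by Chatterjee [14]. Hu [15] used the nonnegativity of the inner product of two semidefinite Hessians to prove Gaussian correlation inequalities for convex functions. Proposition 7 combines these ideas with Eldan's stochastic localization [16]. The martingale method in Appendix D follows Kesten and Lee [17].

## VII. Conclusions and Future Work

We have shown that the random dimer model on $\mathbb Z^d$, $d\ge2$, has a unique optimal invariant state for log-concave weights, and that this state is a function of the weights. It describes the optimum of large tori and controls the fluctuations of their cost. Uniqueness at every interior current gives a strictly convex surface tension.

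The proof gives no rate for the decay of correlations. It does not classify matchings that are merely optimal under finite changes, which may differ from $M$ on sets of zero density. Non-bipartite lattices and general continuous weight distributions also remain to be treated.

## Appendix A: Duality Proofs

### 1. Proof of Lemma 1

We have
$$u(0)-u(2k\mathbf e_i)=\sum_{j=0}^{k-1}\big(g_{\{2j\mathbf e_i,(2j+1)\mathbf e_i\}}-g_{\{(2j+1)\mathbf e_i,(2j+2)\mathbf e_i\}}\big).$$
The summands are stationary and ergodic because $g$ is a factor of i.i.d. variables. They have mean zero because $g$ is balanced. By the $L^1$ ergodic theorem, $\mathbb E|u(2k\mathbf e_i)|=o(k)$.

Any vertex $v$ can be reached from $0$ by $d$ axis segments of even length and at most $d$ further steps. By invariance, $\mathbb E|u(v)|=o(|v|)$.

Let $z=y-\nu$, so that $|z_e|\le1$ and $z$ sums to zero at every vertex. Let $\chi(v)=(1-\|v\|_\infty/R)^+$, and write $e^+$ for the even endpoint of $e$. Then
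$$\sum_e\chi(e^+)g_ez_e=\sum_vu(v)\sum_{e\ni v}\big(\chi(e^+)-\chi(v)\big)z_e .$$
The left side has expectation $\langle g,z\rangle\sum_{v\text{ even}}\chi(v)$, and the last sum has order $R^d$. The expected absolute value of the right side is at most
$$\frac{2d}R\sum_{\|v\|_\infty\le R+1}\mathbb E|u(v)|=o(R^d).$$
Hence $\langle g,z\rangle=0$. ∎

### 2. Proof of Lemma 2

Let $x_k$ be the minimizers. The KKT conditions give an exact field $g_k$ on the torus, with price function $u_k$, such that
$$w+\lambda_kx_k=g_k+r_k,\qquad r_k\ge0,\qquad r_k\cdot x_k=0.\tag{6}$$
The admissible $r_k$ form a closed convex set. We choose its element of least norm, which is equivariant under even shifts.

Every fractional matching $y$ of the torus has $g_k\cdot y=\sum_vu_k(v)$. Therefore
$$\langle g_k,\nu\rangle=\langle g_k,x_k\rangle=\langle w+\lambda_kx_k,x_k\rangle.\tag{7}$$
It follows that $\langle r_k,\nu\rangle=\langle w+\lambda_kx_k,\nu-x_k\rangle$ is bounded, so
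$$\sup_k\mathbb Er_{k,e}<\infty\quad\text{for every } e.\tag{8}$$
The alternating sum of $g_k$ along a closed axis line of the torus is zero. Taking expectations shows that $g_k$ is balanced.

By (8), we may pass to a subsequence along which $(x_k,r_k)$ converges weakly to $(x,r)$ and $\mathbb Eg_k$ converges to a deterministic field $g^0$. The field $g^0$ is exact and balanced. The field $g=w+\lambda x-r$ is exact, and it is integrable by Fatou's lemma. Put
$$\bar g=\mathbb E[g\mid w]-\mathbb Eg+g^0,\qquad\bar r=w+\lambda\mathbb E[x\mid w]-\bar g .$$
Then $\bar g$ is an integrable, exact, balanced factor. By Fatou's lemma again,
$$\bar r=\mathbb E[r\mid w]+\big(\lim_k\mathbb Er_k-\mathbb Er\big)\ge0 .$$
Finally, Lemma 1 and (7) give
$$\langle\bar g,y\rangle=\langle g^0,\nu\rangle=\lim_k\langle w+\lambda_kx_k,x_k\rangle=\langle w+\lambda x,x\rangle,$$
which is (1). ∎

## Appendix B: Proofs for Several Lines

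### 1. A lemma on circulations

Consider a finite multigraph, with loops allowed, and fix an orientation of its edges. A *unit circulation* is a flow with values in $\{-1,0,1\}$ that is conserved at every vertex.

**Lemma 14.** *Suppose the multigraph has $m$ edges and at most $3m/4$ vertices. Give its edges independent symmetric random variables $W_i$ with $\mathbb E|W_i|\ge\mu$. Then*
$$\mathbb E\max_f f\cdot W\ge c_0\mu m,$$
*where $f$ ranges over unit circulations and $c_0>0$ is an absolute constant.*

*Proof:* The binary cycle space has dimension at least $m/4$, and each of its elements has an Eulerian orientation. So there are at least $2^{m/4}$ unit circulations. View them as subsets of the $2m$ directed edges.

The Sauer–Shelah lemma [18] says that a family of subsets of a $2m$-set whose largest shattered set has size $j$ has at most $\sum_{i\le j}\binom{2m}i$ members. Hence some set $I$ of directed edges with $|I|\ge2c_0m$ is shattered. It cannot contain both directions of an edge. By symmetry of the $W_i$, we may assume that its elements have the reference orientation.

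Choose $f$, as a function of $(W_i)_{i\in I}$ only, such that for $i\in I$ we have $f_i=1$ when $W_i>0$ and $f_i\le0$ otherwise. Then $f_iW_i\ge W_i^+$ on $I$, and $\mathbb Ef_iW_i=0$ off $I$. Thus $\mathbb Ef\cdot W\ge\mu|I|/2$. ∎

### 2. Proof of Proposition 6

Suppose that there are two free lines with positive probability. Then for some even vertex $v$,
$$q=\mathbb P(0\text{ and }v\text{ lie on different free lines})>0 .$$

*Step 1: A small perturbation.* Partition $\mathbb R$ into the intervals $[j\kappa,(j+1)\kappa)$. Given $X$, sample all the variables $X'_e$ and $X''_e$ independently, from $\rho$ conditioned on the interval containing $X_e$. Then $w'=X'+h$ has the law of $w$.

Let $r'=\bar r(w')$, let $u'$ be the price function of $w'-r'$, and put $\varphi=u'-u$. We continue to write $\bar x$ for $\bar x(w)$. Applying (2) with weights $w'$ gives
$$\langle r',\bar x\rangle=\langle w',\bar x\rangle-c_*=\langle w'-w,\bar x\rangle .$$

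As the partial derivative of a concave function, $x_{k,e}\in[0,1]$ is nonincreasing in $X_e$. Condition on the other weights and on the interval containing $X_e$. Then $X'_e-X_e$ has mean zero, so the mean of $(X'_e-X_e)x_{k,e}$ is at most $\kappa$ times the oscillation of $x_{k,e}$ on that interval. Each interval has probability at most $\|\rho\|_\infty\kappa$, and the oscillations sum to at most $1$. Letting $k\to\infty$, we get
$$\langle r',\bar x\rangle\le2d\|\rho\|_\infty\kappa^2.\tag{9}$$

We also have
$$\omega(\kappa):=\mathbb E|\varphi(v)-\varphi(0)|\to0\quad\text{as }\kappa\to0.\tag{10}$$
Indeed, $u(v)-u(0)$ is an integrable function of $w$. It can be approximated in $L^1$ by bounded Lipschitz functions of finitely many weights, and $|w'_e-w_e|\le\kappa$.

Let $\sigma$ be a subpath of a free line of $w$, from an even vertex $s$ to an even vertex $t$. Since $\bar r$ vanishes on $\sigma$,
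$$Z_\sigma:=\sigma\cdot(w'-w)=\varphi(s)-\varphi(t)+\sigma\cdot r'.\tag{11}$$

*Step 2: Linking the lines.* Mark each even vertex with probability $p$, independently of everything else. A marked vertex $z$ is a *junction* if $z$ and $z+v$ lie on different free lines. These two vertices are then called *terminals*. A *stretch* is a subpath of a free line between consecutive terminals.

Almost surely, a line containing a terminal contains infinitely many in both directions. Otherwise it would have one or two extreme terminals. Each of its infinitely many even vertices could then send unit mass to them, contradicting the mass transport principle.

We measure densities per even vertex. Junctions have density $qp$. Terminals have density at least $2qp-p^2$. Stretches have the same density as terminals, since each terminal ends two stretches.

Given $w$, two distinct vertices of the same line are both terminals with probability at most $4p^2$, because this needs two distinct marks. Put $L=q/(16p)$. Stretches of length less than $L$ have density at most $4p^2L=qp/4$.

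Call an edge *noisy* if $\mathbb E[\,|X'_e-X''_e|\mid X]\ge\kappa/10$. The probability $\pi(\kappa)$ that an edge is not noisy tends to $0$ with $\kappa$. This is because the rescaled conditional law tends to the uniform law at every interior point of the support.

Call a stretch *good* if it has length at least $L$ and at least half of its edges are noisy. Stretches are edge-disjoint, so those of length at least $L$ that are not good have density at most $4d\pi(\kappa)/L$. For small $p$ and $\kappa$, good stretches therefore have density greater than $3qp/2$.

Take a box with $V$ even vertices. Assign each terminal to one junction that produces it. Form the multigraph whose edges are the good stretches contained in the box and whose vertices are the junctions assigned to their endpoints. By the ergodic theorem, with probability tending to $1$ as the box grows, this multigraph has $m\ge\frac32qpV$ edges and at most $\frac98qpV\le\frac34m$ vertices. Let
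$$\Psi=\max_f\sum_\sigma f_\sigma Z_\sigma\ge0,$$
where $f$ ranges over its unit circulations.

*Step 3: Upper bound.* Substitute (11) into $\Psi$. If the value of $\varphi$ at each terminal is replaced by its value at the assigned junction, the terms in $\varphi$ cancel by conservation. Hence
$$\Psi\le\sum_{\substack{e\text{ in the box}\\ \text{and on a free line}}}r'_e\;+\;2\sum_{\substack{z\text{ marked}\\ z+v\text{ in the box}}}|\varphi(z+v)-\varphi(z)| .$$
Since $\bar x=1/2$ on free lines, (9) and (10) give
$$\mathbb E\Psi\le\big(4d\|\rho\|_\infty\kappa^2+2p\,\omega(\kappa)\big)V.\tag{12}$$

*Step 4: Lower bound.* Given $w$ and the marks, the variables $W_\sigma=\sigma\cdot(X'-X'')$ are independent and symmetric. For a good stretch, Khintchine's inequality followed by Jensen's gives, conditionally,
$$\mathbb E|W_\sigma|\ge\frac1{\sqrt2}\Big(\sum_{e\in\sigma}\big(\mathbb E|X_e'-X_e''|\big)^2\Big)^{1/2}\ge\frac{\kappa\sqrt L}{20}.$$
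The vector $W$ is the difference of two conditionally identically distributed copies of $Z$, and the set of unit circulations is symmetric. So $\mathbb E\max_ff\cdot W\le2\,\mathbb E\Psi$. For large boxes, Lemma 14 yields
$$\mathbb E\Psi\ge c\,\kappa\sqrt p\;V,\tag{13}$$
where $c>0$ depends only on $q$.

Take $p=K\kappa^2$. Then (12) and (13) give
$$c\sqrt K\le4d\|\rho\|_\infty+2K\omega(\kappa).$$
By (10), this is false when $K$ is large and $\kappa$ is small in terms of $K$. ∎

## Appendix C: Proofs for a Single Line

### 1. Proof of Proposition 7

Write $\operatorname{Cov}_t$ and $\operatorname{Var}_t$ for conditional moments given $Y_t$. Given $Y_t$, or equivalently given $(Y_s)_{s\le t}$, the $X_i$ are independent with densities
$$p_i(x)\propto\rho(x)\,e^{Y_{t,i}x-tx^2/2}.$$
The filtering equation [19] (see also [16]) states that, for bounded Borel $\psi$,
$$d\,\mathbb E_t\psi(X)=\sum_j\operatorname{Cov}_t(\psi,X_j)\,d\hat B_{t,j},$$
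where $\hat B$ is a standard Brownian motion. Since $Y_t/t\to X$, Itô's isometry gives
$$\mathbb E(\psi-\mathbb E_T\psi)^2=\int_T^\infty\sum_j\mathbb E\operatorname{Cov}_t(\psi,X_j)^2\,dt.\tag{14}$$

*Step 1: Integration by parts.* Let $\mu_i=\mathbb E_tX_i$, and define
$$Q_i(x)=\int_x^\infty(s-\mu_i)p_i(s)\,ds\ge0,\qquad\theta_i=\frac{t\,Q_i(X_i)}{p_i(X_i)}.$$
For $\psi$ integrable and Lipschitz in $X_i$, integration by parts gives
$$\operatorname{Cov}_t(\psi,X_i)=t^{-1}\mathbb E_t[\theta_i\,\partial_i\psi].\tag{15}$$

We need the known bound $0\le\theta_i\le1$ on this normalized Stein kernel, and include its proof. In the interior of the support,
$$(p_i-tQ_i)'=p_i\cdot\big((\log\rho)'+Y_{t,i}-t\mu_i\big).$$
The last factor is nonincreasing, so $p_i-tQ_i$ is unimodal. Its limits at both ends of the support are nonnegative, because $Q_i$ vanishes there. Hence $p_i\ge tQ_i$.

By (15), $\operatorname{Var}_tX_i=t^{-1}\mathbb E_t\theta_i\le1/t$. Bessel's inequality then gives
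$$\sum_j\operatorname{Cov}_t(\psi,X_j)^2\le t^{-1}\operatorname{Var}_t\psi.\tag{16}$$

*Step 2: $\theta_i$ is close to $1$.* Write $Y_{t,i}/t=X_i+\xi/\sqrt t$ with $\xi$ standard normal, and let $\zeta=\mathbb E[\xi\mid Y_{t,i}]$. Since $t\operatorname{Var}_tX_i=\operatorname{Var}_t\xi$, we have $\mathbb E(1-\theta_i)=\mathbb E\zeta^2$.

The density $\rho$ is unimodal, so its total variation is $2\|\rho\|_\infty$. Therefore
$$\mathbb E|\zeta|=\int\Big|\,\mathbb E\big[\xi\,\big(\rho(z-\xi/\sqrt t)-\rho(z)\big)\big]\Big|\,dz\le\frac{2\|\rho\|_\infty}{\sqrt t}.$$
Also $\mathbb E\zeta^4\le3$. By Hölder's inequality,
$$\mathbb E(1-\theta_i)^2\le\mathbb E(1-\theta_i)\le(\mathbb E|\zeta|)^{2/3}(\mathbb E\zeta^4)^{1/3}\le Ct^{-1/3}.\tag{17}$$

*Step 3: Comparison with a symmetric matrix.* Let $\Phi$ have a Lipschitz gradient with $|\partial_i\Phi|\le4$. Its Hessian exists and is symmetric almost everywhere. Define
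$$K^\Phi_{ij}=\operatorname{Cov}_t(\partial_i\Phi,X_j),\qquad H^\Phi_{ij}=t^{-1}\mathbb E_t[\theta_i\theta_j\,\partial_i\partial_j\Phi].$$
For $j\ne i$, (15) gives $K^\Phi_{ij}-H^\Phi_{ij}=\operatorname{Cov}_t\big((1-\theta_i)\partial_i\Phi,X_j\big)$. By (16) and (17),
$$\mathbb E\sum_{j\ne i}(K^\Phi_{ij}-H^\Phi_{ij})^2\le Ct^{-4/3}.$$

For the diagonal, take $\Phi=f_+$ or $f_-$. Then $\partial_i^2\Phi\le0$, so
$$|K^\Phi_{ii}-H^\Phi_{ii}|\le|K^\Phi_{ii}|=t^{-1}\mathbb E_t\big[\theta_i|\partial_i^2\Phi|\big].$$
The function $\partial_i\Phi$ is monotone in $X_i$ with values in $[0,2]$, so $\mathbb E|\partial_i^2\Phi|\le2\|\rho\|_\infty$. Thus $\mathbb E|K^\Phi_{ii}|\le C/t$. By (16), we also have $|K^\Phi_{ii}|\le C/\sqrt t$. Hence $\mathbb E(K^\Phi_{ii})^2\le Ct^{-3/2}$.

Both matrices are linear in $\Phi$. For $\Phi=f_+\pm f_-$ and $T\ge1$, we conclude that
$$\int_T^\infty\mathbb E\|K^\Phi-H^\Phi\|_{HS}^2\,dt\le CNT^{-1/3}.\tag{18}$$

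*Step 4: Stability of $\nabla G$.* The matrices $H^{f_+}$ and $H^{f_-}$ are negative semidefinite, so $\operatorname{tr}(H^{f_+}H^{f_-})\ge0$. Therefore
$$\|H^{f_+-f_-}\|_{HS}\le\|H^{f_++f_-}\|_{HS}.$$
By (14), $\mathbb E|\nabla\Phi-\mathbb E_T\nabla\Phi|^2=\int_T^\infty\mathbb E\|K^\Phi\|_{HS}^2\,dt$. Applying (18) twice gives
$$\mathbb E|\nabla G-\mathbb E_T\nabla G|^2\le C\,\mathbb E|U-\mathbb E_TU|^2+CNT^{-1/3}.\tag{19}$$

*Step 5: The variance.* By (16) and (15) at time $T$,
$$\operatorname{Var}G\ge\mathbb E\operatorname{Var}_TG\ge T\sum_i\mathbb E\operatorname{Cov}_T(G,X_i)^2=T^{-1}\sum_i\mathbb E\big(\mathbb E_T[\theta_i\,\partial_iG]\big)^2 .$$
Using (17) to replace $\theta_i$ by $1$, we obtain
$$\mathbb E|\mathbb E_T\nabla G|^2\le2T\operatorname{Var}G+CNT^{-1/3}.$$
Adding this to (19) proves (3). ∎

### 2. Proof of Lemma 8

Let $r_k$ and $u_k$ be as in (6). Expand the objective around $x_k$. For any $y$ feasible for $\beta^\pm$, the objective at $y$ exceeds the objective at $x_k$ by
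$$\pm\varepsilon\big(u_k(a)+u_k(b)\big)+r_k\cdot y+\frac{\lambda_k}2|y-x_k|^2.\tag{20}$$

On $A$, the path $\sigma$ is finite and $\bar x=1/2$ on it. By Lemma 5, except on a part of $A$ of vanishing probability, $\sigma$ lies inside the fundamental box of the torus and $x_k>\varepsilon$ on $\sigma$. In that case $r_k=0$ on $\sigma$, and $x_k\pm\varepsilon\sigma$ is feasible for $\beta^\pm$. Comparing it with $x_k^\pm$ in (20) gives
$$0\le r_k\cdot x_k^\pm+\frac{\lambda_k}2|x_k^\pm-x_k|^2\le\frac{\lambda_k}2\varepsilon^2|\sigma|^2.\tag{21}$$
Moreover,
$$u_k(a)+u_k(b)=\sigma\cdot(w+\lambda_kx_k)\to\sigma\cdot w=u(a)+u(b).$$
Together with (20) and (21), this proves the claim about $G_k$.

By (8), the sequence $(x_k,r_k,x_k^+,x_k^-)$ is tight. Let $(\bar x,r,x^+,x^-)$ be any weak limit point. Then $r$ is invariant, $w-r$ is exact, and $r_e\bar x_e=0$ for all $e$. On $A$, (21) shows that $r_ex^\pm_e=0$ for all $e$ and that $|x^\pm-\bar x|\le\varepsilon|\sigma|$.

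On $A$, the vector $z=x^\pm-\bar x\mp\varepsilon\sigma$ is therefore square summable, sums to zero at every vertex, and is supported on $\{r=0\}$. By Lemma 3, this graph is a forest whose components have at most two ends.

Leaf removal shows that $z$ vanishes on every edge that cuts off a finite piece. On each remaining bi-infinite path, $|z_e|$ is constant, and it is zero by square summability. So every limit point has $x^\pm=\bar x\pm\varepsilon\sigma$ on $A$, which gives convergence in probability on $A$. ∎

## Appendix D: Proof of Theorem 12

Let $\mathbb E^e$ denote integration over $X_e$ alone, and put $D_{n,e}=L_n-\mathbb E^eL_n$. The derivative of $L_n$ in $X_e$ is $M_{n,e}$. Therefore
$$D_{n,e}=\int\rho(x')\int_{x'}^{X_e}M_{n,e}\big|_{X_e=s}\,ds\,dx',\qquad|D_{n,e}|\le|X_e|+\mathbb E|X_e| .$$
The density $\rho$ is positive in the interior of its support. So Theorem 11 and dominated convergence give $D_{n,e}\to D_e$ in $L^2$, where $D$ is a factor with $\mathbb E^eD_e=0$.

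Let $D^R_e$ be the conditional expectation of $D_e$ given the weights within distance $R$ of $e$. Then $\mathbb E^eD_e^R=0$, and $D_e^R\to D_e$ in $L^2$ as $R\to\infty$. For large $n$, even shifts define $D_e^R$ on every edge of the torus.

Order the edges $\{v,v+\mathbf e_i\}$ lexicographically in $(v,i)$. Let $\mathcal F_e$ be generated by the torus weights up to and including $e$. Then
$$L_n-\mathbb EL_n=\sum_e\mathbb E[D_{n,e}\mid\mathcal F_e]\qquad\text{and}\qquad S_n^R:=\sum_e\mathbb E[D_e^R\mid\mathcal F_e]$$
are both sums of martingale differences. By orthogonality and invariance,
$$\limsup_n n^{-d}\,\mathbb E\big(L_n-\mathbb EL_n-S_n^R\big)^2\le\tfrac12\sum_{e\ni0}\mathbb E(D_e-D_e^R)^2.\tag{22}$$
The right side tends to $0$ as $R\to\infty$.

The $O(n^{d-1})$ terms of $S_n^R$ near the boundary of the fundamental box contribute variance $O(n^{d-1})$. The other terms belong to a $\Gamma$-invariant field with finite dependence range and all moments. The central limit theorem for such fields [20] gives $n^{-d/2}S_n^R\Rightarrow\mathcal N(0,\varsigma_R^2)$, with convergence of variances. By (22), $\varsigma_R$ converges to some $\varsigma<\infty$, and both limits in the theorem follow.

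It remains to show that $\varsigma>0$. Let
$$\tau(x)=\rho(x)^{-1}\int_x^\infty(s-\mathbb EX_e)\rho(s)\,ds,$$
which is positive in the interior of the support. Integration by parts gives $\operatorname{Cov}(L_n,X_e)=\mathbb E[\tau(X_e)M_{n,e}]$. Hence, at each even vertex $v$,
$$\sum_{e\ni v}\operatorname{Cov}(L_n,X_e)\ge\mathbb E\min_{e\ni v}\tau(X_e)>0 .$$
Bessel's inequality now gives
$$\operatorname{Var}L_n\ge\sum_e\frac{\operatorname{Cov}(L_n,X_e)^2}{\operatorname{Var}X_e}\ge cn^d .\qquad∎$$

## References

[1] S. Caracciolo, R. Fabbricatore, M. Gherardi, R. Marino, G. Parisi, and G. Sicuro, "Criticality and conformality in the random dimer model," arXiv:2012.13956, 2020.

[2] C. Zeng, A. A. Middleton, and Y. Shapir, "Ground-state roughness of the disordered substrate and flux lines in $d=2$," *Phys. Rev. Lett.*, vol. 77, pp. 3204–3207, 1996.

[3] K. Krishnan and G. Ray, "Uniqueness and CLT for the ground state of the disordered monomer-dimer model on $\mathbb Z^d$," arXiv:2406.13089, 2024.

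[4] R. M. Burton and M. Keane, "Density and uniqueness in percolation," *Comm. Math. Phys.*, vol. 121, pp. 501–505, 1989.

[5] V. Gajić, J. Huang, and B. Rimoldi, "Competition of wireless providers for atomic users," arXiv:1007.1087, 2010.

[6] M. Kang and M. Liu, "Uniqueness and locality of the ground state of the disordered monomer-dimer models on independently weighted unimodular Bienaymé–Galton–Watson trees," arXiv:2603.19003, 2026.

[7] "Disordered monomer-dimer ground states on bipartite graphs," arXiv:2612.23299, 2026.

[8] D. J. Aldous, "The $\zeta(2)$ limit in the random assignment problem," *Random Structures Algorithms*, vol. 18, pp. 381–418, 2001.

[9] G. Mordant, "A central limit theorem for the random assignment problem," arXiv:2608.05123, 2026.

[10] C. M. Newman and D. L. Stein, "Are there incongruent ground states in 2D Edwards–Anderson spin glasses?" *Comm. Math. Phys.*, vol. 224, pp. 205–218, 2001.

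[11] M. Aizenman and J. Wehr, "Rounding effects of quenched randomness on first-order phase transitions," *Comm. Math. Phys.*, vol. 130, pp. 489–528, 1990.

[12] S. Sheffield, *Random Surfaces*, Astérisque, vol. 304, 2005.

[13] M. Bowen, G. Kun, and M. Sabok, "Perfect matchings in hyperfinite graphings," arXiv:2106.01988, 2021.

[14] S. Chatterjee, *Superconcentration and Related Topics*. Springer, 2014.

[15] Y. Hu, "Itô–Wiener chaos expansion with exact residual and correlation, variance inequalities," *J. Theoret. Probab.*, vol. 10, pp. 835–848, 1997.

[16] R. Eldan, "Thin shell implies spectral gap up to polylog via a stochastic localization scheme," *Geom. Funct. Anal.*, vol. 23, pp. 532–569, 2013.

[17] H. Kesten and S. Lee, "The central limit theorem for weighted minimal spanning trees on random points," *Ann. Appl. Probab.*, vol. 6, pp. 495–527, 1996.

[18] N. Sauer, "On the density of families of sets," *J. Combin. Theory Ser. A*, vol. 13, pp. 145–147, 1972.

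[19] M. Fujisaki, G. Kallianpur, and H. Kunita, "Stochastic differential equations for the non linear filtering problem," *Osaka J. Math.*, vol. 9, pp. 19–40, 1972.

[20] E. Bolthausen, "On the central limit theorem for stationary mixing random fields," *Ann. Probab.*, vol. 10, pp. 1047–1050, 1982.
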